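\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Curvatures of nonnegatively curved polyhedral spaces]{Lipschitz--Killing curvatures of nonnegatively curved polyhedral spaces}
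\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the sign of the Lipschitz--Killing curvatures of Cheeger, M\"uller and Schrader on polyhedral spaces whose cone angles are at most $2\pi$.
We prove that they are nonnegative, at every face and in every dimension.
In particular, the local form of Hopf's sign conjecture holds for nonnegatively curved piecewise flat spaces.
We also prove that the round sphere maximizes the discrete Hilbert--Einstein functional among spherical polyhedral spaces with such cone angles, and we find all the maximizers.
The proofs rest on the self-adjointness of $d+d^*$ on polyhedral cones and on a formula for the curvature in terms of the holonomy of Brownian loops.
\end{abstract}

\maketitle

\section{Introduction}

The Lipschitz--Killing curvatures of a Riemannian manifold form a sequence which starts with the volume and the scalar curvature and ends with the Chern--Gauss--Bonnet integrand.
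Their polyhedral counterparts were developed by Cheeger, M\"uller and Schrader \cite{CMS}, following Regge \cite{Re}, Banchoff \cite{Ba} and Cheeger \cite{C1}; see \cite{Iz} for a survey.
Here we determine the sign of these counterparts under a lower curvature bound.

Suppose $X$ is a finite simplicial complex whose maximal simplices all have the same dimension.
We call $X$ a Euclidean, spherical or hyperbolic \emph{polyhedral space} if its simplices are non-degenerate geodesic simplices of curvature $0$, $1$ or $-1$ respectively, glued by isometries.
A \emph{polyhedral cone} $C$ is the Euclidean cone over a spherical polyhedral space, which is called the link of $C$.
The faces of $C$ are its apex $o$ and the simplicial cones over the simplices of the link.
A point is a polyhedral cone with empty link.

Let $F\subseteq G$ be faces of a polyhedral space or cone $X$.
At an interior point of $F$, the vectors which are orthogonal to $F$ and point into $G$ form a simplicial cone $G_F$.
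For fixed $F$, these cones are the faces of a polyhedral cone $X_F$ of dimension $\codim F$, the \emph{normal cone} of $F$.
In particular, $C_o=C$.

\begin{definition}\label{Def: angle condition}
Suppose $X$ is a polyhedral space or a polyhedral cone.
We say that $X$ satisfies the \emph{angle condition} if, for every face $F$, the link of $X_F$
\begin{description}
\item[(a)] consists of two points when $\codim F=1$;
\item[(b)] is connected when $\codim F\geq2$;
\item[(c)] has length $\theta_F\leq 2\pi$ when $\codim F=2$.
\end{description}
\end{definition}

A connected $X$ satisfies the angle condition exactly when it is an Alexandrov space without boundary whose curvature is bounded below by that of its faces \cite{BGP}.
The condition is inherited by normal cones.

For a simplicial cone $G$ with linear span $V_G$, let $\beta(G)$ be the fraction of the unit ball of $V_G$ that lies in $G$.
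Let $\gamma(G)$ be the fraction that lies in the dual cone $\{y\in V_G\mid \langle y,x\rangle\geq0 \text{ for all } x\in G\}$.
These are the interior and the exterior angle of $G$.
Both equal $1$ if $G$ is a point.

\begin{definition}[\cite{CMS}]\label{Def: curvature}
The \emph{Gauss--Bonnet curvature} of a polyhedral cone $C$ is
\begin{equation}\label{Eq: K}
K(C)=\sum_{G}(-1)^{\dim G}\gamma(G),
\end{equation}
where $G$ runs over all faces of $C$, including the apex.
The curvature at a face $F$ of a polyhedral space or cone $X$ is $K_F=K(X_F)$.
For a polyhedral space, set
\begin{equation*}
\mathcal{R}_k(X)=\sum_{\codim F=k}K_F\vol(F).
\end{equation*}
\end{definition}

If $X$ is Euclidean, then $K_F$ is the density along $F$ of the Lipschitz--Killing curvature measure of order $\codim F$, and the curvatures at the vertices add up to $\chi(X)$.
Under the angle condition, the values of $K_F$ in codimensions $0,1,2,3$ are
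\begin{equation*}
1,\qquad 0,\qquad 1-\frac{\theta_F}{2\pi},\qquad 1-\frac12\chi(\text{link of }X_F),
\end{equation*}
and all four are nonnegative.
From codimension four on, $K_F$ is an alternating sum involving volumes of spherical simplices of dimension at least three, and its sign cannot be read off.

In the smooth case, nonnegative sectional curvature makes the Chern--Gauss--Bonnet integrand nonnegative in dimension four \cite{Chern}, but not in dimension six \cite{Ge}.
Thus the local form of Hopf's sign conjecture fails for Riemannian manifolds.
It does hold when the curvature operator is nonnegative; see \cite{BK}.
Cheeger's vanishing theorem \cite{C2} indicates that the angle condition is an analogue of the latter assumption, and Petrunin's work on polyhedral approximations \cite{Pe} supports this view.
The analogy leads to the following sign problem, which is the nonnegatively curved counterpart of the local conjecture of Charney and Davis \cite{CD}.

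\begin{problem}\label{Prob: sign}
Does the angle condition force $K_F\geq0$ in every codimension?
\end{problem}

The answer is classical for the boundary of a convex polytope.
To our knowledge, the general case has been open from codimension four on.
Smoothings of polyhedral spaces by Ricci flow are constructed in \cite{LMPS} and, recently, by Bamler and Cabezas-Rivas \cite{BC}.
To extract the sign of $K_F$ from a smoothing, one would also have to identify the limits of the higher order curvature measures.
The convergence theorem of \cite{CMS} goes in the opposite direction, and that of Lebedeva and Petrunin \cite{LP} concerns expressions linear in the curvature.
We solve Problem \ref{Prob: sign} without smoothing.

\begin{theorem}\label{Thm: sign}
Suppose $X$ is a polyhedral space or a polyhedral cone satisfying the angle condition.
Then $K_F\geq0$ for every face $F$ of $X$.
In particular, all Lipschitz--Killing curvature measures of a nonnegatively curved Euclidean polyhedral space without boundary are nonnegative.
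\end{theorem}

The sign comes from an explicit formula.
Suppose $C$ is a polyhedral cone satisfying the angle condition.
Removing the faces of codimension at least two leaves a connected flat Riemannian manifold $C^\circ$.
Let $p_t$ be its minimal heat kernel.
Let $W^x$ be the Wiener measure, of total mass $p_1(x,x)$, on continuous loops $\omega:[0,1]\rightarrow C^\circ$ based at $x$, and set $\W=\int_{C^\circ}W^x\,dx$.
Denote the holonomy of $\omega$ by $g_\omega$, and set
\begin{equation*}
\rk(C)=\max_\omega\ \rank(\Id-g_\omega).
\end{equation*}
If $C$ is a point, then $\W$ is a unit mass and $\rk(C)=0$.

\begin{theorem}\label{Thm: holonomy}
Suppose $C$ is an $n$-dimensional polyhedral cone satisfying the angle condition. Then
\begin{equation}\label{Eq: loop formula}
K(C)=\int\det(\Id-g_\omega)\,d\W(\omega).
\end{equation}
Moreover, $K(C)>0$ if and only if $\rk(C)=n$.
In general, $\rk(C)$ is the largest codimension of a face $F$ of $C$ with $K_F>0$.
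\end{theorem}

Summing over the vertices gives the local form of Hopf's conjecture.

\begin{corollary}
Suppose $X$ is a Euclidean polyhedral space satisfying the angle condition.
Then every term of the Gauss--Bonnet formula $\chi(X)=\sum_vK_v$ is nonnegative.
Furthermore, $\chi(X)>0$ if and only if, for some vertex $v$, some loop in $X_v^\circ$ has a holonomy without nonzero fixed vectors.
\end{corollary}

\begin{remark}
Let $C$ be the quotient of $\R^n$ by a finite orthogonal group containing no reflections.
If $\Id-g$ is invertible, then
$\int_{\R^n}(4\pi)^{-n/2}e^{-|x-gx|^2/4}dx=1/\det(\Id-g)$.
In this case, (\ref{Eq: loop formula}) says that $K(C)$ is the proportion of group elements without nonzero fixed vectors.
\end{remark}

For a spherical polyhedral space $X$ of dimension $m$, the discrete Hilbert--Einstein functional, or Regge action, is
\begin{equation*}
\mathcal{F}(X)=\sum_{\codim F=2}(2\pi-\theta_F)\vol(F)+(m-1)\vol(X).
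\end{equation*}
Theorem \ref{Thm: holonomy} yields a sharp bound for it, together with rigidity.

\begin{theorem}\label{Thm: Hilbert-Einstein}
Suppose $X$ is a connected spherical polyhedral space of dimension $m\geq2$ satisfying the angle condition. Then
\begin{equation}\label{Eq: HE inequality}
\mathcal{F}(X)\leq(m-1)\vol(\Sph^m).
\end{equation}
Equality holds if and only if $X$ is isometric to the $(m-2)$-fold spherical suspension of a $2$-sphere with a spherical cone metric whose cone angles are at most $2\pi$.
\end{theorem}

\begin{remark}
Inequality (\ref{Eq: HE inequality}) improves Bishop's inequality $\vol(X)\leq\vol(\Sph^m)$ by the total angle defect.
For a 3-manifold with edge lengths $l_e$, it reads $\sum_e(2\pi-\theta_e)l_e+2\vol(X)\leq4\pi^2$.
For smooth manifolds with curvature operator at least $1$, a sharp inequality between the total scalar curvature and the volume was recently proved by Ge, Li and Li \cite{GLL}.
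They also discard the higher order terms of a Gauss--Bonnet formula.
In our setting, the sign of those terms is the content of Theorem \ref{Thm: sign}.
\end{remark}

The proofs start from the fact that $\det(\Id-\lambda g)\geq0$ for an orthogonal matrix $g$ and $0\leq\lambda\leq1$.
By the Feynman--Kac formula, the heat kernel of Witten's harmonic oscillator \cite{Wi} on $C^\circ$ therefore has a nonnegative pointwise supertrace.
Probabilistic formulas for Witten's heat kernel were used by Bismut \cite{Bi}, and the heat equation approach to $K(C)$ is due to Cheeger \cite{C1}.
Two further steps are needed.
First, the Feynman--Kac formula describes the Friedrichs extension, whereas the cancellation of McKean and Singer \cite{MS} requires the square of a self-adjoint operator.
Theorem \ref{Thm: self-adjoint} shows that the two agree under the angle condition.
Its proof follows the inductive analysis on cones of Cheeger \cite{C1,C2} and Chou \cite{Chou}.
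Second, the supertrace has to be compared with the alternating sum (\ref{Eq: K}).
We do this in Theorem \ref{Thm: expansion}, by an inclusion-exclusion over tangent cones of the kind used in Arthur's truncation \cite{Ar}.

Theorem \ref{Thm: self-adjoint} fails already for a two-dimensional cone of angle greater than $2\pi$.
For this reason we obtain nothing on the following conjecture, whose right-angled case for $k=2$ is a theorem of Davis and Okun \cite{DO}.

\begin{conjecture}[Charney--Davis \cite{CD}]
Suppose $C$ is a polyhedral cone of dimension $2k$ whose link is a $\mathrm{CAT}(1)$ sphere. Then $(-1)^kK(C)\geq0$.
\end{conjecture}

Section \ref{section 2} describes the tangent cones of a polyhedral cone and the angle relations that we need.
Section \ref{section 3} proves the self-adjointness of $d+d^*$.
Section \ref{section 4} contains the proofs of Theorem \ref{Thm: sign} and Theorem \ref{Thm: holonomy}, and Section \ref{section 5} contains the proof of Theorem \ref{Thm: Hilbert-Einstein}.

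\section{Tangent cones of polyhedral cones}\label{section 2}

In Sections \ref{section 2}--\ref{section 4}, $C$ is a polyhedral cone of dimension $n\geq1$ satisfying the angle condition.
The letter $A$ denotes positive constants which depend only on $C$ and may change from line to line.

Let $I$ be the set of one-dimensional faces of $C$, and let $e_i$ be the unit vector on the ray $i\in I$.
A face $H$ is determined by the set $I_H\subseteq I$ of its rays, and $\{e_i\}_{i\in I_H}$ is a basis of $V_H$.
For $x\in V_H$, write
\begin{equation*}
x=\sum_{i\in I_H}s_i(x)e_i,\qquad s_i(x)=0\ \text{ for } i\notin I_H,\qquad r(x)=|x|.
\end{equation*}
The triangle inequality gives
\begin{equation}\label{Eq: large coordinate}
\max_{i\in I}s_i(x)\geq r(x)/n,\qquad x\in C.
\end{equation}

The \emph{tangent cone} $T_F$ along a face $F$ is glued from the convex cones
\begin{equation*}
H+V_F=\{x\in V_H\mid s_i(x)\geq0 \text{ for } i\notin I_F\},\qquad H\supseteq F.
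\end{equation*}
Since $H+V_F$ is the orthogonal product $V_F\times H_F$, we have
\begin{equation*}
T_F=V_F\times C_F,\qquad T_o=C.
\end{equation*}
The functions $r$ and $s_i$ are well defined and Lipschitz on $T_F$.
For $i\notin I_F$, the function $s_i$ depends only on the second factor.
It is either zero or a positive multiple of one of the coordinates of $C_F$, and every coordinate of $C_F$ arises in this way.

Set $T_F^\circ=V_F\times C_F^\circ$.
By Definition \ref{Def: angle condition} (a), each point of $T_F^\circ$ has a neighborhood isometric to an open subset of $\R^n$, on which $r$ is the Euclidean norm.
If $n=1$, then $C^\circ=C=\R$.
The manifold $C^\circ$ is connected, that is, any two $n$-faces are joined by a chain of $n$-faces in which consecutive ones share an $(n-1)$-face.
Indeed, by induction on the dimension this holds for $n$-faces with a common ray, and the link of $C$ is connected for $n\geq2$.

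\begin{lemma}\label{Lem: charts}
Suppose $F\subseteq G$ are faces of $C$.
The inequalities $s_i>0$, $i\in I_G\setminus I_F$, define the same space $U_{F,G}$ in $T_F$ and in $T_G$.
This identification preserves $r$ and all $s_i$, and it is a Riemannian isometry from $U_{F,G}\cap T_F^\circ$ to $U_{F,G}\cap T_G^\circ$.
\end{lemma}
\proof
A piece $H+V_F$ of $T_F$ contains a point satisfying the inequalities only if $H\supseteq G$.
Hence both spaces are glued from the sets
\begin{equation*}
\{x\in V_H\mid s_i(x)>0 \text{ for } i\in I_G\setminus I_F,\ \ s_i(x)\geq0 \text{ for } i\notin I_G\},\qquad H\supseteq G.
\end{equation*}
Such a point $x$ lies in $T_F^\circ$, and likewise in $T_G^\circ$, exactly when the set $I_G\cup\{i\mid s_i(x)>0\}$ has at least $n-1$ elements.
\qed

The next lemma is a form of the combinatorial lemma of Langlands and Arthur \cite{Ar}.
We write $\one[\,\cdot\,]$ for the indicator of a condition.

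\begin{lemma}\label{Lem: product}
Suppose $G$ is a simplicial cone of dimension $j\geq1$ and $v\in V_G$. The function
\begin{equation*}
\Pi_v(y)=\prod_{i\in I_G}\Big(\one[s_i(y)>s_i(v)]-\one[\langle y,e_i\rangle>0]\Big),\qquad y\in V_G,
\end{equation*}
satisfies $\int_{V_G}|\Pi_v(y)|\,dy\leq|v|^j$.
\end{lemma}
\proof
If $\Pi_v(y)\neq0$, then for each $i$ exactly one of the two inequalities holds.
Hence $s_i(y-v)\langle y,e_i\rangle\leq0$.
Summing over $i$ gives $\langle y-v,y\rangle\leq0$, so $y$ lies in a fixed ball of diameter $|v|$.
The volume of this ball is at most $|v|^j$.
\qed

The case $v=0$ gives McMullen's angle relations \cite{Mc} and the following known consequence.

\begin{corollary}\label{Cor: recursion}
The curvatures at the faces of $C$ satisfy $\sum_F\beta(F)K_F=1$.
\end{corollary}
\proof
Expand $\Pi_0$ and integrate it against the standard Gaussian measure on $V_G$.
For a face $F\subseteq G$, the conditions $\langle y,e_i\rangle>0$, $i\in I_F$, involve only the projection of $y$ to $V_F$.
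The conditions $s_i(y)>0$, $i\in I_G\setminus I_F$, involve only its projection to $V_F^\perp$.
Therefore
\begin{equation}\label{Eq: McMullen}
\sum_{F\subseteq G}(-1)^{\dim F}\gamma(F)\beta(G_F)=0
\end{equation}
for every simplicial cone $G$ of positive dimension.
Define square matrices indexed by the faces of $C$ by
$P_{FG}=(-1)^{\dim G-\dim F}\gamma(G_F)$ and $Q_{FG}=\beta(G_F)$ for $F\subseteq G$, with all other entries zero.
Applying (\ref{Eq: McMullen}) to the cones $G_E$, $E\subsetneq G$, gives $PQ=\Id$.
Hence $QP=\Id$.
Since $\sum_GP_{FG}=K_F$, the claim follows by summing the row of $QP$ indexed by $o$.
\qed

\section{The operator $d+d^*$ on polyhedral cones}\label{section 3}

For a Riemannian manifold $N$, let $\Omega_c(N)$ be the space of smooth complex forms with compact support, and set $D=d+d^*$.
Let $\Dom_{\max}$ be the space of $u\in L^2$ with $Du\in L^2$ in the sense of distributions on $N$.
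Let $\Dom_{\min}$ be the closure of $\Omega_c(N)$ in the graph norm.
The operator $D$ is essentially self-adjoint if the two domains agree, or equivalently if the equations $Du=\pm\sqrt{-1}\,u$ have no nonzero $L^2$ solutions.
With $c(\xi)=\xi\wedge{}-\iota_\xi$, we have $D(\phi u)=\phi Du+c(d\phi)u$.
Thus multiplication by a bounded Lipschitz function is continuous on both domains.
If $N$ is flat, then $D^2=\nabla^*\nabla$.

\subsection{A spectral gap on the link}

Let $n\geq2$ and $L^\circ=C^\circ\cap\{r=1\}$.
Let $E$ be the restriction to $L^\circ$ of the flat bundle of complex forms on $C^\circ$, and set $\mathcal{H}=L^2(L^\circ;E)$.
Radial parallel transport identifies a form on $C^\circ$ with a family $u(r)$ of sections of $E$.
Take a local orthonormal coframe $\xi_0=dr,\xi_1,\dots,\xi_{n-1}$ along $L^\circ$, and set $c_j=c(\xi_j)$. Then
\begin{equation}\label{Eq: polar}
D=c_0\Big(\partial_r-\frac1r\Gamma\Big),\qquad \Gamma=\sum_{j=1}^{n-1}c_0c_j\nabla_j.
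\end{equation}

\begin{lemma}\label{Lem: gap}
The operator $S=\Gamma+\frac{n-1}{2}$ is symmetric on $C_c^\infty(L^\circ;E)$, and on this space
\begin{equation*}
\|Sw\|\geq\frac{n-1}{2}\|w\|.
\end{equation*}
\end{lemma}
\proof
At a point where the frame of $L^\circ$ is synchronous, we have $\nabla_jc_0=c_j$ and $\nabla_jc_j=-c_0$ for $j\geq1$.
Hence $\nabla_j(c_0c_j)=c_j^2-c_0^2=0$.
Since $c_0c_j$ is skew-adjoint, $\Gamma$ is symmetric.
The same relations give $\Gamma c_0=-c_0(\Gamma+n-1)$.
Apply $D^2=\nabla^*\nabla$ to a form which is independent of $r$. By (\ref{Eq: polar}), we obtain
\begin{equation*}
\nabla^*\nabla=\Gamma(\Gamma+n-2)\quad\text{on } L^\circ.
\end{equation*}

\noindent\textbf{Case 1: } $n\geq3$.
We argue as in Friedrich's eigenvalue estimate \cite{Fr}.
The Cauchy--Schwarz inequality gives $|\Gamma w|^2\leq(n-1)|\nabla w|^2$. Therefore
\begin{align*}
0&\leq(n-1)\|\nabla w\|^2-\|\Gamma w\|^2\\
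&=(n-2)\big(\|\Gamma w\|^2+(n-1)\langle\Gamma w,w\rangle\big)
=(n-2)\Big(\|Sw\|^2-\frac{(n-1)^2}{4}\|w\|^2\Big).
\end{align*}

\noindent\textbf{Case 2: } $n=2$.
Now $L^\circ$ is a circle of length $\theta\leq2\pi$, with arc length parameter $\vartheta$.
Trivialize $E$ by $1$, $\xi_0\wedge\xi_1$, $\xi_0$, $\xi_1$.
In this frame $J=c_0c_1$ is a constant skew-adjoint matrix with $J^2=-\Id$.
The first two sections are parallel, while $\nabla_1\xi_0=\xi_1=J\xi_0$ and $\nabla_1\xi_1=-\xi_0=J\xi_1$.
Hence $S=J\partial_\vartheta+\frac12$ on even forms and $S=J\partial_\vartheta-\frac12$ on odd forms.
Fourier series diagonalize $S$, with eigenvalues $\frac{2\pi k}{\theta}\pm\frac12$, $k\in\mathbb{Z}$.
Since $\frac{2\pi}{\theta}\geq1$, none of them lies in $(-\frac12,\frac12)$.
\qed

\begin{remark}
In the proof of Theorem \ref{Thm: sign}, the assumption $\theta_F\leq2\pi$ is used only in Case 2 above.
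\end{remark}

\subsection{Essential self-adjointness}

\begin{lemma}\label{Lem: product with line}
If $D$ is essentially self-adjoint on $N$, then it is essentially self-adjoint on $\R\times N$.
\end{lemma}
\proof
Let $D_1$ and $D_2$ be the self-adjoint closures of $D$ on $\R$ and on $N$.
Let $\varepsilon$ be the parity operator on forms on $\R$.
The closure of $D$ on $\R\times N$ extends $D_1\otimes1+\varepsilon\otimes D_2$, defined on the algebraic tensor product of the two domains.
Since $\varepsilon$ anticommutes with $D_1$, it preserves the spectral subspace of $D_1$ for $[-R,R]$.
The algebraic tensor product of the spectral subspaces of $D_1$ and $D_2$ for $[-R,R]$ is therefore invariant, and the operator has norm at most $2R$ on it.
As $R$ varies, we obtain a dense set of analytic vectors.
By Nelson's theorem \cite[Theorem X.39]{RS}, a closed symmetric operator with this property is self-adjoint.
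\qed

\begin{theorem}\label{Thm: self-adjoint}
Suppose $C$ is a polyhedral cone of dimension $n\geq1$ satisfying the angle condition.
Then $D$ is essentially self-adjoint on $C^\circ$.
\end{theorem}
\proof
We use induction on $n$. The case $C=\R$ is standard, so let $n\geq2$.

\noindent\textbf{Step 1: } If $u\in\Dom_{\max}$ vanishes outside $\{\epsilon\leq r\leq R\}$ for some $0<\epsilon<R$, then $u\in\Dom_{\min}$.

By (\ref{Eq: large coordinate}), the functions
\begin{equation*}
\phi_i=\frac{(s_i-\frac{r}{2n})_+}{\sum_{l\in I}(s_l-\frac{r}{2n})_+},\qquad i\in I,
\end{equation*}
form a partition of unity on $C\setminus\{o\}$, and they are Lipschitz on $\{r\geq\epsilon/2\}$.
The form $\phi_iu$ vanishes outside $\{s_i\geq\frac{\epsilon}{2n}\}$.
By Lemma \ref{Lem: charts}, we may regard it as an element of the maximal domain on $T_i^\circ=\R\times C_i^\circ$.
By the induction hypothesis and Lemma \ref{Lem: product with line}, it is a limit in the graph norm of forms in $\Omega_c(T_i^\circ)$.
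Multiply these forms by a Lipschitz function of $s_i$ which is $1$ for $s_i\geq\frac{\epsilon}{2n}$ and $0$ for $s_i\leq\frac{\epsilon}{4n}$.
The products are Lipschitz forms with compact support in $U_{o,i}\cap C^\circ$, and they still converge to $\phi_iu$.
Hence $\phi_iu\in\Dom_{\min}$ for every $i$.

\noindent\textbf{Step 2: } The operator $S$ is essentially self-adjoint on $C_c^\infty(L^\circ;E)$.

Set $\tau=\log r$ and $w(\tau)=r^{(n-1)/2}u(r)$. By (\ref{Eq: polar}),
\begin{equation}\label{Eq: norms}
\|u\|^2=\int_\R\|w\|_{\mathcal H}^2\,e^{\tau}d\tau,\qquad
\|Du\|^2=\int_\R\|w'-Sw\|_{\mathcal H}^2\,e^{-\tau}d\tau.
\end{equation}
Suppose $v\in\mathcal{H}$ and $Sv\in\mathcal{H}$ in the sense of distributions.
Choose a real function $\psi\in C_c^\infty(\R)$ with $\int\psi^2=1$.
Step 1 applies to the form corresponding to $w=\psi v$.
Thus there are smooth compactly supported $w_k$ such that
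\begin{equation*}
w_k\rightarrow\psi v,\qquad f_k:=w_k'-Sw_k\rightarrow\psi'v-\psi Sv\qquad\text{in } L^2_{\mathrm{loc}}(\R;\mathcal{H}).
\end{equation*}
The sections $v_k=\int\psi w_k\,d\tau$ belong to $C_c^\infty(L^\circ;E)$ and converge to $v$.
Moreover, $Sv_k=-\int(\psi'w_k+\psi f_k)\,d\tau\rightarrow Sv$.
This proves Step 2.
From now on $S$ denotes the self-adjoint closure.
By Lemma \ref{Lem: gap}, its spectrum is disjoint from $(-\frac12,\frac12)$.

\noindent\textbf{Step 3: } If $u\in\Dom_{\max}$ vanishes for large $r$, then $\int_{C^\circ}|u|^2/r<\infty$.

The claim is that $w\in L^2(\R;\mathcal{H})$.
The function $f=w'-Sw$ vanishes for large $\tau$, so $f\in L^2(\R;\mathcal{H})$ by (\ref{Eq: norms}).
We have $\|(\sqrt{-1}\,\lambda-S)^{-1}\|\leq2$ for all $\lambda\in\R$.
The Fourier transform in $\tau$ therefore gives a weak solution $\widetilde w\in L^2(\R;\mathcal{H})$ of $\widetilde w'-S\widetilde w=f$.
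The difference $z=w-\widetilde w$ satisfies $\langle z,v\rangle'=\langle z,Sv\rangle$ in the sense of distributions for $v\in C_c^\infty(L^\circ;E)$, and by Step 2 for all $v$ in the domain of $S$.
Consequently, if $P$ is the spectral projection of $S$ for a bounded interval, then $Pz(\tau)=e^{\tau S}z_P$ for some $z_P$ in the range of $P$.
On the other hand,
\begin{equation*}
\int_0^{\infty}\|z\|_{\mathcal H}^2\,d\tau<\infty,\qquad \int_{-\infty}^0\|z\|_{\mathcal H}^2\,e^\tau d\tau<\infty.
\end{equation*}
For the interval $[\frac12,R]$, we have $\|Pz(\tau)\|\geq\|z_P\|$ when $\tau\geq0$.
For the interval $[-R,-\frac12]$, we have $\|Pz(\tau)\|^2e^\tau\geq\|z_P\|^2$ when $\tau\leq0$.
In both cases $z_P=0$.
Since $R$ is arbitrary, $z=0$.

\noindent\textbf{Step 4: } The number $\langle Du,u\rangle$ is real for every $u\in\Dom_{\max}$.

Cutting off at large radii approximates $u$ in the graph norm, so we may assume that $u$ vanishes for large $r$.
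Set $\eta_\epsilon=\min\{1,(r/\epsilon-1)_+\}$.
By Step 1, $\eta_\epsilon u\in\Dom_{\min}$, and hence $\langle D(\eta_\epsilon u),u\rangle=\langle\eta_\epsilon u,Du\rangle$.
It follows that
\begin{equation*}
2\,|\mathrm{Im}\langle\eta_\epsilon Du,u\rangle|\leq\int|d\eta_\epsilon|\,|u|^2\leq2\int_{\{r\leq2\epsilon\}}\frac{|u|^2}{r}.
\end{equation*}
By Step 3, the right side tends to $0$ with $\epsilon$.

Step 4 excludes nonzero $L^2$ solutions of $Du=\pm\sqrt{-1}\,u$, which completes the induction.
\qed

\subsection{The harmonic oscillator}

For $a>0$, consider Witten's operator
\begin{equation*}
D_a=D+a\,(r\,dr\wedge{}+\iota_{r\partial_r})
\end{equation*}
on $\Omega_c(C^\circ)$. It exchanges even and odd forms.
The usual computation on $\R^n$ \cite{Wi} is local, and it gives
\begin{equation}\label{Eq: oscillator}
D_a^2=\nabla^*\nabla+a^2r^2+a(2p-n)\quad\text{on $p$-forms}.
\end{equation}

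\begin{corollary}\label{Cor: oscillator}
The operator $D_a$ is essentially self-adjoint, and the kernel of its closure is spanned by the function $e^{-ar^2/2}$.
\end{corollary}
\proof
Since $[D_a,\phi]=c(d\phi)$, the forms which vanish for large $r$ are dense in the maximal domain of $D_a$.
The difference $D_a-D$ is bounded where $r$ is bounded.
By Theorem \ref{Thm: self-adjoint} and a further radial cutoff, these forms lie in the minimal domain of $D_a$.

Let $u\in\Omega_c(C^\circ)$ have components $u_p$ of degree $p$.
Integrating (\ref{Eq: oscillator}) by parts gives
\begin{equation*}
\|D_au\|^2=\|\nabla u+a\,r\,dr\otimes u\|^2+2a\sum_pp\,\|u_p\|^2.
\end{equation*}
By approximation, an element $u$ of the kernel of the closure has degree $0$ and satisfies $d(e^{ar^2/2}u)=0$.
Since $C^\circ$ is connected, $u$ is a multiple of $e^{-ar^2/2}$.
Conversely, this function is in $L^2$ and is annihilated by $D_a$. It therefore lies in the maximal domain, which is the domain of the closure.
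\qed

\section{Nonnegativity of Lipschitz--Killing curvatures}\label{section 4}

\subsection{A positive supertrace}

The measures $W^x$ and $\W$ are defined by the minimal heat kernel on any Riemannian manifold $N$, complete or not.
We use the following standard properties; see \cite{DT,Gr2,Hsu}.
\begin{description}
\item[(W1)] Every homotopy class of loops at $x$ has positive $W^x$-measure. Its measure is a value of the minimal heat kernel of the universal cover.
\item[(W2)] For an open set $U\subseteq N$, the restriction of $\W$ to the loops contained in $U$ is the measure $\W$ of $U$.
\item[(W3)] The measure $\W$ of a Riemannian product is the product of the measures of the factors.
\item[(W4)] Let $N$ be flat and let $q\geq0$ be a smooth function. The Friedrichs extension of $\nabla^*\nabla+q$ on $p$-forms has a smooth heat kernel $k_t$, and
\begin{equation*}
\tr k_1(x,x)=\int\exp\Big(-\int_0^1q(\omega(t))\,dt\Big)\tr(\Lambda^pg_\omega)\,dW^x(\omega).
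\end{equation*}
\end{description}
Property (W4) is the Feynman--Kac formula.
For incomplete $N$, it follows from the Dirichlet case by exhausting $N$ with relatively compact smooth domains.

Set $\rho(\omega)=\max_td(\omega(0),\omega(t))$, where $d$ is the Riemannian distance of $C^\circ$.

\begin{lemma}\label{Lem: exit}
For all $x\in C^\circ$ and $R\geq0$, we have $W^x\{\rho\geq R\}\leq Ae^{-R^2/5}$.
\end{lemma}

This is a routine heat kernel estimate, and its proof is given in Appendix \ref{appendix a}.

For a loop $\omega$ in $T_F^\circ$ and $a>0$, set
\begin{equation}\label{Eq: weight}
w_a(\omega)=\exp\Big(-a^2\int_0^1r(\omega(t))^2dt\Big)\det\big(e^{a}\Id-e^{-a}g_\omega\big).
\end{equation}
The real eigenvalues of an orthogonal matrix are $\pm1$, and the others come in conjugate pairs. Hence
\begin{equation}\label{Eq: positivity}
w_a(\omega)>0,\qquad\det(\Id-g_\omega)\geq0.
\end{equation}
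The weight of a loop in $T_F^\circ=V_F\times C_F^\circ$ is the product of the weights of its two components.

\begin{proposition}\label{Prop: probability}
For every $a>0$, the measure $w_a\,d\W$ on the loops in $C^\circ$ has total mass $1$.
\end{proposition}
\proof
Let $\overline D_a$ be the closure of $D_a$.
By Corollary \ref{Cor: oscillator}, the operator $H_a=\overline D_a^{\,2}=\overline D_a^{\,*}\overline D_a$ is the Friedrichs extension of (\ref{Eq: oscillator}).
By (W4), the pointwise trace of the kernel of $e^{-H_a}$ on $p$-forms is
\begin{equation*}
h_p(x)=e^{a(n-2p)}\int\exp\Big(-a^2\int_0^1r(\omega(t))^2dt\Big)\tr(\Lambda^pg_\omega)\,dW^x(\omega).
\end{equation*}
Separate the loops with $\rho<r(x)/2$ from the others. Lemma \ref{Lem: exit} gives
\begin{equation*}
|h_p(x)|\leq Ae^{na}\big(e^{-a^2r(x)^2/4}+e^{-r(x)^2/20}\big),
\end{equation*}
which is integrable over $C^\circ$.
By the semigroup property, $\int h_p$ is the square of the Hilbert--Schmidt norm of $e^{-H_a/2}$ on $p$-forms.
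Hence $e^{-H_a}$ is of trace class, with trace $\int h_p$ on $p$-forms.
Since
\begin{equation*}
\sum_p(-1)^pe^{a(n-2p)}\tr(\Lambda^pg)=\det(e^a\Id-e^{-a}g),
\end{equation*}
the supertrace of $e^{-H_a}$ equals $\int w_a\,d\W$.

The operator $\overline D_a$ maps the even part of each eigenspace of $H_a$ with positive eigenvalue isomorphically onto the odd part.
Thus only the kernel contributes to the supertrace, and by Corollary \ref{Cor: oscillator} it contributes $1$.
\qed

\subsection{Inclusion-exclusion over tangent cones}

Call a loop in $T_G^\circ$ \emph{full} if each $s_i$ with $i\notin I_G$ vanishes somewhere on it.
Let $\mathcal{E}_G$ be the set of full loops in $T_G^\circ$.
In particular, $\mathcal{E}_o$ is the set of full loops in $C^\circ$.
A loop in $V_G\times C_G^\circ$ is full if and only if its second component is a full loop of the cone $C_G$.

\begin{lemma}\label{Lem: moments}
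For every $j\geq0$, we have $\int_{\mathcal{E}_o}\big(1+\max_tr(\omega(t))\big)^j\,d\W(\omega)<\infty$.
\end{lemma}
\proof
Let $\omega$ be a full loop based at $x$.
By (\ref{Eq: large coordinate}), one of the Lipschitz functions $s_i$ is at least $r(x)/n$ at $x$, and it vanishes at some point of $\omega$.
Hence $r(x)\leq A\rho(\omega)$, and so $\max_tr(\omega(t))\leq A\rho(\omega)$.
The full loops with $l\leq\rho<l+1$ are therefore based in a set of volume at most $A(l+1)^n$.
By Lemma \ref{Lem: exit}, the integral is bounded by a constant times $\sum_{l\geq0}(l+1)^{n+j}e^{-l^2/5}$.
\qed

The main step is the following comparison between $K(C)$ and the weight of the full loops.

\begin{theorem}\label{Thm: expansion}
Suppose $C$ is a polyhedral cone of dimension $n\geq1$ satisfying the angle condition.
Set $k'=\max_{G\neq o}\rk(C_G)$, so that $k'\leq n-1$. Then for $0<a\leq1$,
\begin{equation}\label{Eq: expansion}
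\Big|K(C)-\int_{\mathcal{E}_o}w_a\,d\W\Big|\leq A\,a^{n-k'}.
\end{equation}
\end{theorem}
\proof
Fix a face $F$.
By Proposition \ref{Prop: probability} for the cone $\R$ and by (W3), $w_a\,d\W$ is a probability measure on the loops in $V_F$.
The distribution of the base point is absolutely continuous and invariant under the orthogonal group, so it gives mass $\gamma(F)$ to the interior of the dual cone of $F$.
On the loops in $C_F^\circ$, the measure $w_a\,d\W$ also has mass $1$. This is Proposition \ref{Prop: probability} for $C_F$, or is trivial if $C_F$ is a point.
Therefore
\begin{equation}\label{Eq: gamma}
\gamma(F)=\int_{\text{loops in }T_F^\circ}\ \prod_{i\in I_F}\one[\langle\omega(0),e_i\rangle>0]\ w_a\,d\W.
\end{equation}

Given a loop $\omega$ in $T_F^\circ$, consider the set
\begin{equation*}
I_F\cup\{i\notin I_F\mid s_i>0\text{ on }\omega\}.
\end{equation*}
It is contained in $I_H$ whenever $\omega(0)\in H+V_F$. Hence it equals $I_G$ for a unique face $G\supseteq F$.
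By Lemma \ref{Lem: charts}, the loops which give the face $G$ are exactly the loops in $\mathcal{E}_G$ on which $s_i>0$ for all $i\in I_G\setminus I_F$.
This identification preserves $w_a$, and by (W2) it preserves $\W$.
So (\ref{Eq: gamma}) becomes
\begin{equation*}
\gamma(F)=\sum_{G\supseteq F}\int_{\mathcal{E}_G}\ \prod_{i\in I_F}\one[\langle\omega(0),e_i\rangle>0]\prod_{i\in I_G\setminus I_F}\one[s_i>0\text{ on }\omega]\ w_a\,d\W.
\end{equation*}
Multiply by $(-1)^{\dim F}$ and sum over $F$.
The faces of $G$ correspond to all the subsets of $I_G$, so we obtain $K(C)=\sum_GJ_G$, where
\begin{equation}\label{Eq: J}
J_G=\int_{\mathcal{E}_G}\ \prod_{i\in I_G}\Big(\one[s_i>0\text{ on }\omega]-\one[\langle\omega(0),e_i\rangle>0]\Big)\,w_a\,d\W.
\end{equation}
The term $J_o$ is the integral in (\ref{Eq: expansion}).

It remains to estimate $J_G$ when $j=\dim G\geq1$.
Write $\omega\in\mathcal{E}_G$ as $(y+\zeta,\sigma)$, where $y\in V_G$, $\zeta$ is a loop in $V_G$ based at $0$, and $\sigma$ is a full loop in $C_G^\circ$.
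Then $d\W(\omega)=dy\,dW^0(\zeta)\,d\W(\sigma)$.
For $i\in I_G$, we have
\begin{equation*}
\langle\omega(0),e_i\rangle=\langle y,e_i\rangle,\qquad s_i(\omega(t))=s_i(y)+s_i(\zeta(t),\sigma(t)).
\end{equation*}
Hence the product in (\ref{Eq: J}) is the function $\Pi_v(y)$ of Lemma \ref{Lem: product}, with
\begin{equation*}
v=-\sum_{i\in I_G}\Big(\min_ts_i(\zeta(t),\sigma(t))\Big)e_i.
\end{equation*}
The vector $v$ does not depend on $y$, and $|v|\leq A\big(\max_t|\zeta(t)|+\max_tr(\sigma(t))\big)$.

The holonomy $g_\omega=\Id\oplus g_\sigma$ has the eigenvalue $1$ with multiplicity at least $n-k'$.
Each such eigenvalue contributes a factor $2\sinh a$ to (\ref{Eq: weight}), so $w_a(\omega)\leq Aa^{n-k'}$.
Integrating first in $y$ and using Lemma \ref{Lem: product}, we get
\begin{equation*}
|J_G|\leq Aa^{n-k'}\int_{\sigma\text{ full}}\int\Big(\max_t|\zeta(t)|+\max_tr(\sigma(t))\Big)^j\,dW^0(\zeta)\,d\W(\sigma).
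\end{equation*}
The maximum of a Euclidean Brownian bridge has finite moments.
Together with Lemma \ref{Lem: moments} for $C_G$, which is trivial if $C_G$ is a point, this shows that the double integral is finite.
\qed

\subsection{The holonomy formula}\

\noindent\textbf{Proof of Theorem \ref{Thm: holonomy}:}
The case $n=0$ is trivial, so let $n\geq1$.
A loop in $C^\circ$ which is not full lies in $U_{o,i}$ for some ray $i$.
By Lemma \ref{Lem: charts}, its holonomy is $\Id\oplus g_\sigma$ for a loop $\sigma$ in $C_i^\circ$. Thus
\begin{equation}\label{Eq: not full}
\rank(\Id-g_\omega)\leq k'<n\qquad\text{for }\omega\notin\mathcal{E}_o.
\end{equation}
As $a\rightarrow0$, the weights $w_a$ converge boundedly to $\det(\Id-g_\omega)$, and $\W(\mathcal{E}_o)<\infty$ by Lemma \ref{Lem: moments}.
Theorem \ref{Thm: expansion} gives $K(C)=\int_{\mathcal{E}_o}\det(\Id-g_\omega)\,d\W$.
By (\ref{Eq: not full}), the integrand vanishes outside $\mathcal{E}_o$, which proves (\ref{Eq: loop formula}).

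Set $k=\rk(C)$, and let $\mathcal{M}$ be the set of loops with $\rank(\Id-g_\omega)=k$.
The holonomy groups at different base points are conjugate, so $\W(\mathcal{M})>0$ by (W1).
By (\ref{Eq: loop formula}) and (\ref{Eq: positivity}), $K(C)>0$ if and only if $k=n$.

Suppose $K_F>0$.
By what we have just proved, some loop $\sigma$ in $C_F^\circ$ satisfies $\rank(\Id-g_\sigma)=\codim F$.
If all coordinates of $y\in V_F$ are large, then the loop $(y,\sigma)$ lies in $U_{o,F}$, and so it is a loop in $C^\circ$.
Hence $k\geq\codim F$.

Finally, we show by induction on $n$ that some face $F$ with $K_F>0$ has $\codim F\geq k$.
If $k\leq k'$, choose $G\neq o$ with $\rk(C_G)\geq k$.
The normal cones of the faces of $C_G$ are the cones $C_F$ with $F\supseteq G$, so the induction hypothesis for $C_G$ provides the required face.
If $k>k'$, then $\mathcal{M}\subseteq\mathcal{E}_o$ by (\ref{Eq: not full}).
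For each $\omega\in\mathcal{M}$, the quantity $a^{k-n}w_a(\omega)$ has a positive limit as $a\rightarrow0$.
Theorem \ref{Thm: expansion} and Fatou's lemma give
\begin{equation*}
\liminf_{a\rightarrow0}\,a^{k-n}K(C)\geq\liminf_{a\rightarrow0}\Big(\int_{\mathcal{M}}a^{k-n}w_a\,d\W-Aa^{k-k'}\Big)>0.
\end{equation*}
Hence $K(C)>0$, and we can take $F=o$.
\qed

\noindent\textbf{Proof of Theorem \ref{Thm: sign}:}
The normal cone $X_F$ satisfies the angle condition.
By (\ref{Eq: loop formula}) and (\ref{Eq: positivity}), $K_F=K(X_F)\geq0$.
\qed

\section{Rigidity for the discrete Hilbert--Einstein functional}\label{section 5}

\subsection{Parallel vector fields}

We use the splitting theorem \cite[Theorem 10.5.1]{BBI}: a complete locally compact Alexandrov space of nonnegative curvature which contains a line is isometric to the product of $\R$ with a space of the same kind.

\begin{lemma}\label{Lem: splitting}
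Suppose $C$ is an $n$-dimensional polyhedral cone satisfying the angle condition.
If $C^\circ$ carries $q$ linearly independent parallel vector fields, then $C$ is isometric to a product $\R^q\times C'$.
\end{lemma}
\proof
For a parallel field $Y$, set $f_Y=\langle Y,r\partial_r\rangle$.
On each $n$-face this is a linear function with gradient $Y$, and these functions agree across $(n-1)$-faces.
Since every $C_F^\circ$ is connected, they agree on all common faces.
Thus $f_Y$ is a $|Y|$-Lipschitz function on $C$, homogeneous of degree one.

Suppose $|Y|=1$, and set $Z(\lambda)=\int_Ce^{\lambda f_Y-r^2/2}$.
Apply the divergence theorem to $e^{\lambda f_Y-r^2/2}Y$ on each $n$-face.
The boundary terms cancel in pairs, and we get $Z'(\lambda)=\lambda Z(\lambda)$.
Hence $Z(\lambda)=Z(0)e^{\lambda^2/2}$.
If we had $f_Y\leq br$ for some $0<b<1$, then $Z(\lambda)\leq A(1+\lambda)^{n-1}e^{b^2\lambda^2/2}$ for $\lambda>0$, which is impossible.
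So $f_Y$ attains the value $1$ on the compact set $\{r=1\}$.
Replacing $Y$ by $-Y$, we see that it also attains the value $-1$ there.
Since $f_Y$ is $1$-Lipschitz, the two corresponding rays form a line through $o$, on which $f_Y$ is an arc length parameter.

By the splitting theorem, $C=\R^l\times C''$, where $C''$ contains no line.
Write $o=(0,o'')$.
Every line through $o$ lies in $\R^l\times\{o''\}$.
A $1$-Lipschitz function on $\R^l$ which equals $t$ at $tv$ for all $t\in\R$, where $|v|=1$, is the function $\langle\cdot,v\rangle$.
Therefore $Y\mapsto f_Y|_{\R^l\times\{o''\}}$ is an injective linear map into the dual of $\R^l$.
This gives $l\geq q$.
\qed

\subsection{The sharp inequality}\

\noindent\textbf{Proof of Theorem \ref{Thm: Hilbert-Einstein}:}
Let $C$ be the cone over $X$.
Since $X$ is connected and $m\geq2$, the cone $C$ satisfies the angle condition.
The cone over a $j$-simplex $F$ of $X$ has interior angle $\vol(F)/\vol(\Sph^j)$ and normal cone $X_F$.
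Corollary \ref{Cor: recursion} therefore reads
\begin{equation*}
K(C)+\sum_{k=0}^m\frac{\mathcal{R}_k(X)}{\vol(\Sph^{m-k})}=1.
\end{equation*}
Using $2\pi\vol(\Sph^{m-2})=(m-1)\vol(\Sph^m)$ and the values of $K_F$ in codimensions $0,1,2$, we obtain
\begin{equation}\label{Eq: deficit}
1-\frac{\mathcal{F}(X)}{(m-1)\vol(\Sph^m)}=K(C)+\sum_{k=3}^m\frac{\mathcal{R}_k(X)}{\vol(\Sph^{m-k})}.
\end{equation}
By Theorem \ref{Thm: sign}, the right side is nonnegative. This proves (\ref{Eq: HE inequality}).

The value $\mathcal{F}(X)$ depends only on the metric of $X$, because $\theta_F/2\pi$ is the volume density at the interior points of $F$.
Suppose $X$ is the $(m-2)$-fold suspension of a closed surface $\Sigma$ with a spherical cone metric.
Then $\vol(X)/\vol(\Sph^m)=\vol(\Sigma)/4\pi$.
Each cone point $v$ of $\Sigma$ gives an $(m-2)$-dimensional hemisphere in $X$ with the same cone angle $\theta_v$, and these hemispheres carry all the angle defect.
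By the Gauss--Bonnet formula for $\Sigma$,
\begin{equation}\label{Eq: suspension}
\frac{\mathcal{F}(X)}{(m-1)\vol(\Sph^m)}=\frac{1}{4\pi}\Big(\vol(\Sigma)+\sum_v(2\pi-\theta_v)\Big)=\frac{\chi(\Sigma)}{2}.
\end{equation}
Thus equality holds in (\ref{Eq: HE inequality}) when $\Sigma$ is a sphere.

Conversely, assume equality.
By (\ref{Eq: deficit}) and Theorem \ref{Thm: sign}, the curvature vanishes at every face of $C$ of codimension at least three.
Theorem \ref{Thm: holonomy} gives $\rk(C)\leq2$.
Let $\mathcal{G}\subseteq O(m+1)$ be the closure of the holonomy group of $C^\circ$.
Then $\rank(\Id-g)\leq2$ for all $g\in\mathcal{G}$.
Let $V$ be the orthogonal complement of the subspace fixed by $\mathcal{G}$.
The function $\tr(g|_V)$ has Haar average zero, since $V$ contains no nonzero invariant vector.
On the other hand, $\tr(g|_V)\geq\dim V-4$ for all $g\in\mathcal{G}$, with strict inequality near the identity.
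Hence $\dim V\leq3$, and $C^\circ$ carries $m-2$ linearly independent parallel vector fields.

By Lemma \ref{Lem: splitting}, $C=\R^{m-2}\times C'$, and we may assume that $o\in\{0\}\times C'$.
The coordinates of $\R^{m-2}$ are affine along geodesics, so they are linear on every face of $C$.
Their common zero set $C'$ is therefore a three-dimensional polyhedral cone.
Like $C$, it is a nonnegatively curved Alexandrov space without boundary.
Its link $\Sigma$ is thus a closed connected surface with a spherical cone metric whose cone angles are at most $2\pi$, and $X$ is the $(m-2)$-fold suspension of $\Sigma$.
By (\ref{Eq: suspension}), $\chi(\Sigma)=2$, so $\Sigma$ is a sphere.
\qed

\appendix
\section{Proof of Lemma \ref{Lem: exit}}\label{appendix a}

The Nash inequality
\begin{equation}\label{Eq: Nash}
\|f\|_2^{2+4/n}\leq A\,\|df\|_2^2\,\|f\|_1^{4/n}
\end{equation}
holds for compactly supported Lipschitz functions on $\R^n$.
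By even reflection, it holds for such functions on a closed orthant, with no boundary condition.
By a linear change of variables, it holds on every $n$-face of $C$.
Given $f\in C_c^\infty(C^\circ)$, apply it on the $n$-face where the $L^2$ norm of $f$ is largest.
As there are finitely many faces, this proves (\ref{Eq: Nash}) on $C^\circ$.

Nash's argument (see \cite[Chapter 14]{Gr2}) now gives $p_t(x,x)\leq At^{-n/2}$ for all $x\in C^\circ$ and $t>0$.
By a theorem of Grigor'yan \cite{Gr1}, on any connected Riemannian manifold, complete or not, such a bound for the minimal heat kernel implies
\begin{equation}\label{Eq: Gaussian}
p_t(x,y)\leq At^{-n/2}\exp\Big(-\frac{d(x,y)^2}{5t}\Big).
\end{equation}

A loop at $x$ with $\rho\geq R$ is at distance $R$ from $x$ at some time in $[0,\frac12]$ or at some time in $[\frac12,1]$.
By time reversal, these two events have the same $W^x$-measure.
Let $B_t$ be the diffusion with transition density $p_t$ started at $x$.
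Let $T$ be the first time at which $d(x,B_t)=R$, with $T=\infty$ if there is no such time.
The strong Markov property and (\ref{Eq: Gaussian}) give
\begin{equation*}
W^x\{\rho\geq R\}\leq2\,\mathbb{E}\Big[\one[T\leq\tfrac12]\,p_{1-T}(B_T,x)\Big]\leq2^{1+n/2}Ae^{-R^2/5}.
\end{equation*}
This is the required estimate.
\qed

\end{document}
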